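\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{The dynamical Bogomolov conjecture for lifts of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\epsilon{\varepsilon}
\def\bar{\overline}
\def\m{{\mathfrak m}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hh}{\hat{h}}
\newcommand{\ord}{\operatorname{ord}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setting}[thm]{Setting}
\newtheorem{notation}[thm]{Notation}
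\newtheorem*{cl}{Claim}
\newtheorem*{clproof}{Proof of Claim}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $F$ be an endomorphism of $\PP^N$ whose reduction at some prime is a power of Frobenius. We prove the dynamical Manin--Mumford and Bogomolov conjectures for $F$, with a lower bound for the essential minimum that is polynomial in the degree. We also prove the dynamical Lehmer conjecture for $F$ up to an $\epsilon$ in the exponent. This applies, for instance, to $z^2+c$ for every algebraic integer $c$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
The dynamical Manin--Mumford and Bogomolov conjectures were proposed by Zhang \cite{Zhang95,Zhang06}. Let $F$ be an endomorphism of $\PP^N$ of degree at least $2$ over a number field $K$, and let $\hh$ be its canonical height \cite{CS93}. The first conjecture predicts that a subvariety with a Zariski dense set of preperiodic points is preperiodic. The second predicts the same under the weaker hypothesis that the \textit{essential minimum}
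\[
	\mu(V):=\inf\{\theta \mid \text{the points } x\in V(\bar K) \text{ with } \hh(x)\le\theta \text{ are Zariski dense in } V\}
\]
vanishes. Ghioca--Tucker--Zhang \cite{GTZ11} found counterexamples coming from complex multiplication, so the problem is to decide for which maps the predictions hold.

Outside algebraic groups, few cases are known. Ghioca--Nguyen--Ye \cite{GNY18} treated both conjectures for split endomorphisms of $(\PP^1)^N$. The first conjecture was proved for generic endomorphisms by Fakhruddin \cite{Fakhruddin14}, and for a large class of polynomial maps of the plane by Dujardin--Favre--Ruggiero \cite{DFR23}.

We call $F=(F_0:\dots:F_N)$ a \textit{lift of Frobenius} if, at some place above a prime $p$, the forms $F_i$ are integral and reduce to $x_i^q$, where $q>1$ is a power of $p$. In each degree $q$ this is a $p$-adically open condition. The closest earlier results are due to Medvedev--Scanlon \cite{MS14} and Xie \cite{Xie18}. They showed that, for a lift of Frobenius, a subvariety with a dense set of \textit{periodic} points is periodic. This leaves out the strictly preperiodic points, which can be arbitrarily ramified at $p$, and it gives no information on heights.

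We prove both conjectures for every lift of Frobenius, in every dimension.

\begin{thm}[Theorem \ref{thm bogomolov}] \label{main 1}
	Let $F$ be a lift of Frobenius on $\PP^N$ over a number field $K$, and let $\epsilon>0$. There is an effectively computable $c>0$ such that
	\[
		\mu(V)\ge c\,(\deg V)^{-\dim V-2-\epsilon}
	\]
	for every $K$-irreducible subvariety $V\subseteq \PP^N_K$ that is not preperiodic.
\end{thm}

\begin{thm}[Theorem \ref{thm manin mumford}] \label{main 2}
	Let $F$ be a lift of Frobenius on $\PP^N$ over $\C_p$. Every irreducible subvariety with a Zariski dense set of preperiodic points is preperiodic.
\end{thm}

For points, the exponent in Theorem \ref{main 1} can be improved. Silverman's dynamical Lehmer conjecture \cite[Conjecture 3.25]{Silverman07} asserts that $\hh(x)\ge c/\delta$ for non-preperiodic points $x\in\PP^1(\bar K)$ of degree $\delta$. For a general rational map, Baker's estimate \cite{Baker06} gives only $\exp(-O(\delta\log\delta))$. The bound $c\,\delta^{-1-\epsilon}$ is known for maps coming from $\mathbb{G}_m$ \cite{Dobrowolski79} and from elliptic curves with complex multiplication \cite{Laurent83}. Habegger--Schmidt \cite{HS24} obtained $c\,\delta^{-2}$ for certain postcritically finite polynomials $z^p+a$. The next theorem has no postcritical hypothesis.

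\begin{thm}[Theorem \ref{thm lehmer}] \label{main 3}
	Let $F$, $K$ and $\epsilon$ be as in Theorem \ref{main 1}. There is an effectively computable $c>0$ such that
	\[
		\hh(x)\ge c\,[K(x):K]^{-1-\epsilon}
	\]
	for every $x\in\PP^N(\bar K)$ that is not preperiodic.
\end{thm}

For $N=1$ the exponent cannot be taken below $1$, as the iterated preimages of a wandering point show. We do not remove the $\epsilon$; for $z^2$, doing so is Lehmer's problem.

\begin{eg}[Remark \ref{rem reductions}]
	Theorem \ref{main 3} holds for $z^{p^k}+a$ whenever $a\in\bar\Q$ is integral at some place above $p$. It also holds for $z^2+a$ whenever $a$ is a rational number whose denominator is not divisible by $4$.
\end{eg}

Our local argument resembles a computation of Yamaguchi \cite[Proposition 3.1]{Yamaguchi26}. He writes the first transition map of a perfectoid tower as $x\mapsto X^p+pa$ and expands the defining equations of the ring along this expression. Comparing the $p$-th power part with the Taylor part, which is divisible by $p$, gives an obstruction to the existence of the tower. We apply a similar expansion to the iterates of $F$ and the equations of $V$. The $p$-th power part keeps the orbit of $V$ in a $p$-adic tube around $V$, and the divisibility of the Taylor part contracts the tube at every step. If $V$ is not preperiodic, many distinct subvarieties are thus packed into a thin tube. The product formula then prevents them from having dense small points.

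Playing Frobenius congruences against the product formula is Dobrowolski's idea \cite{Dobrowolski79}. It was put in determinant form by Cantor--Straus \cite{CS82} and developed for subvarieties of tori by Amoroso--David \cite{AD03}. The $p$-adic estimate of a determinant follows Heath-Brown \cite{HB02}, and the spanning set in Lemma \ref{lem spanning} comes from Baker \cite{Baker06} and Looper \cite{Looper24}. Splitting into cases according to ramification, as in Section 6, goes back to Amoroso--Dvornicich \cite{AD00}.

Section 2 fixes notation and collects standard facts. Section 3 contains the local congruences, and Section 4 the global inequality. Theorems \ref{main 1}, \ref{main 3} and \ref{main 2} are proved in Sections 5, 6 and 7, respectively.

\section{Preliminaries}
\begin{notation}
All fields over which we study dynamics have characteristic zero, and subvarieties are closed and reduced.
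\begin{enumerate}
\item $F^j$ is the $j$-th iterate of $F$. For a vector $x$, we write $x^m$ for its coordinatewise $m$-th power.
\item $V$ is \textit{preperiodic} if $F^a(V)=F^b(V)$ for some $a\neq b$.
\item If $V$ has pure dimension, $\deg V$ is the sum of the degrees of its geometric components.
\item $H_V(D)$ is the dimension of the space of forms of degree $D$ modulo those vanishing on $V$.
\end{enumerate}
\end{notation}

\subsection{Product formulas}
A \textit{product formula} on a field $K$ is a measure space $(M,\nu)$ of absolute values of $K$ with two properties. First, for each $a\in K^\times$, the function $\log|a|_v$ is integrable and has integral zero. Second, the archimedean members form a set of finite measure and restrict to the usual absolute value on $\Q$. On a number field we always use the set of places, with $\nu(\{v\})=[K_v:\Q_v]/[K:\Q]$. The next lemma is needed only in Section 7.

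\begin{lem} \label{lem moriwaki}
	Let $A$ be a finitely generated domain of characteristic zero and let $\m$ be a maximal ideal. The fraction field $K$ of $A$ has a product formula containing a discrete absolute value $w$ such that $\nu(\{w\})>0$, $|a|_w\le1$ for $a\in A$, and $|a|_w<1$ for $a\in\m$.
\end{lem}
\begin{proof}
	Take an integral projective $\Z$-scheme containing $\operatorname{Spec}A$ as a dense open subset, blow up $\m$, and normalize. Let $B$ be the result and $e$ its relative dimension. Embed $B$ in a projective space, and let $\bar H$ be $\OO(1)$ with the Fubini--Study metric. By \cite[\S3.2]{Moriwaki00}, every $a\in K^\times$ satisfies
	\[
		\sum_\Gamma \ord_\Gamma(a)\,\widehat{\deg}\bigl(\hat c_1(\bar H|_\Gamma)^e\bigr)=\int_{B(\C)}\log|a|\;c_1(\bar H)^e,
	\]
	where $\Gamma$ runs over the prime divisors of $B$. The weights are nonnegative, and they are positive for vertical $\Gamma$. Almost every point of $B(\C)$ defines an embedding $K\to\C$, so this is a product formula. Let $w$ correspond to a prime divisor lying over $\m$.
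\end{proof}

\subsection{Lifts of Frobenius}
Sections 3--6 take place in the following situation.

\begin{setting} \label{setting}
	$K$ is a field with a product formula, and $w\in M$ is a discrete absolute value of residue characteristic $p>0$ with $\nu(\{w\})>0$. Let $\OO\subseteq K$ be its valuation ring and $\pi$ a uniformizer. For a power $q>1$ of $p$, we are given forms of degree $q$
	\[
		F_i=x_i^q+\pi A_i,\qquad A_i\in\OO[x_0,\dots,x_N]\quad(0\le i\le N).
	\]
	We write $F$ for the induced endomorphisms of both $\mathbb{A}^{N+1}$ and $\PP^N$. If $K$ is a number field, we also assume that $a^q\equiv a\pmod\pi$ for all $a\in\OO$.
\end{setting}

\begin{rem} \label{rem reductions}
	Replacing $F$ by an iterate changes neither $\hh$ nor the preperiodic subvarieties, so the last assumption is harmless. Theorems \ref{main 1} and \ref{main 3} are also unaffected by conjugation and by finite extensions of $K$, apart from the value of $c$.

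	If $a$ is integral at a place above $p$, the $n$-th iterate of $z^{p^k}+a$ reduces to $z^{p^{kn}}+\sum_{i<n}a^{p^{ki}}$. The sum vanishes when $n$ is $p$ times the degree of the residue field. Next, $z^2+a$ is conjugate to $z^2+\lambda z$, where $\lambda^2-2\lambda+4a=0$. This is a lift of Frobenius if $|4a|_w<1$ at a place $w$ above $2$.
\end{rem}

Let $\bar K_v$ be an algebraic closure of the completion of $K$ at $v$, and let $\bar\OO$ be the valuation ring of $\bar K_w$. We normalize the valuation of $\bar K_w$ by $\ord\pi=1$. The order of a vector is the minimum of the orders of its coordinates, and a vector of order $0$ is \textit{primitive}. Two vectors are \textit{congruent to order $t$} if their difference has order at least $t$. The map $F$ preserves primitive vectors.

Let $\|\cdot\|_v$ be the maximum norm and put $G_v(x):=\lim_n q^{-n}\log\|F^n(x)\|_v$. Then $G_v(F(x))=qG_v(x)$ and $G_w(x)=\log\|x\|_w$. The $F_i$ have no common zero in $\PP^N$, so the Nullstellensatz gives $\|x\|_v^q\le c_v\|F(x)\|_v$, where $\log c_v\ge0$ is integrable. With $C_v:=(\log c_v)/(q-1)$, it follows that
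\begin{equation} \label{eq green}
	\log\|x\|_v\le G_v(x)+C_v .
\end{equation}

If $K$ is a number field and a point is represented by $x\in L^{N+1}$ with $L/K$ finite, its canonical height is
\begin{equation} \label{eq height}
	\hh(x)=\int_M\frac1{[L:K]}\sum_{\tau:L\to\bar K_v}G_v(\tau x)\,d\nu(v),
\end{equation}
where $\tau$ runs over the $K$-embeddings. We have $\hh\circ F=q\hh$, and $\hh$ is positive at non-preperiodic points \cite{CS93}.

Over other fields we only consider preperiodic points, and we set $\hh=0$ for them. After rescaling, a vector $x$ representing such a point is itself preperiodic. Then $G_v(\tau x)=0$ for all $v$ and $\tau$, and \eqref{eq height} remains true.

\subsection{Projective algebra}
\begin{lem} \label{lem hilbert}
	Let $Z\subseteq\PP^N$ have pure dimension $d<N$ and degree $E$.	\begin{enumerate}
	\item $H_Z(D)\le E\binom{D+d}{d}$.
	\item If $D\ge(2d+1)E$, then $H_Z(D)\ge\frac12E\binom{D+d}{d}$.
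	\item If $D<E$, then $H_Z(D)\ge\binom{D+d+1}{d+1}$.
	\end{enumerate}
\end{lem}
\begin{proof}
	Assertion (1) is Chardin's theorem \cite{Chardin89}. A general linear projection maps $Z$ onto a reduced hypersurface of degree $E$ in $\PP^{d+1}$, and $H_Z$ is at least the Hilbert function of this hypersurface. This gives (3). For $D\ge (2d+1)E$, it gives
	\[
		H_Z(D)\ge\sum_{i=0}^{E-1}\binom{D-i+d}{d}\ge E\binom{D+d}{d}\prod_{j=1}^d\Bigl(1-\frac{E}{D+j}\Bigr),
	\]
	and the product is at least $1-dE/D\ge1/2$.
\end{proof}

\begin{lem} \label{lem noether}
	Let $O$ be a valuation ring of an algebraically closed field, and let $V\subseteq\PP^N$ be a subvariety of dimension $d$ over that field. Let $R$ be the quotient of $O[x_0,\dots,x_N]$ by the ideal generated by the forms vanishing on $V$. There is an $O$-basis $\ell_0,\dots,\ell_N$ of the linear forms such that $R$ is finite over $O[\ell_0,\dots,\ell_d]$.
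\end{lem}
\begin{proof}
	Each graded piece of $R$ is finitely generated and torsionfree, hence free. The reduction of $R$ therefore has Hilbert function $H_V$ and dimension $d+1$. Lift a linear system of parameters of the reduction, complete it to a basis, and apply Nakayama's lemma in each degree.
\end{proof}

\section{Congruences along an orbit}
In this section, we expand $F$ at the place $w$ and show that the iterates of a subvariety approach one another.

\begin{lem} \label{lem expansion}
	Let $x,y\in\bar\OO^{N+1}$ and $j\ge0$.
	\begin{enumerate}
	\item $F^j(x)\equiv x^{q^j}\pmod\pi$.
	\item If the coefficients $a$ of $f\in\OO[x_0,\dots,x_N]$ satisfy $a^q\equiv a\pmod\pi$, then $f(F^j(x))\equiv f(x^{q^j})\equiv f(x)^{q^j}\pmod\pi$.
	\item If $0<t\le1$ and $\ord(x-y)\ge tq^{-j}$, then $\ord(F^j(x)-F^j(y))\ge t$.
	\item If $\ord(x-y)\ge1$, then $\ord(F^j(x)-F^j(y))\ge j+1$.
	\end{enumerate}
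\end{lem}
\begin{proof}
	Assertions (1) and (2) hold because $\bar\OO/\pi\bar\OO$ has characteristic $p$. For $h:=y-x$, we have
	\[
		F_i(y)-F_i(x)=h_i^q+\sum_{k=1}^{q-1}\binom qk x_i^{q-k}h_i^k+\pi\bigl(A_i(x+h)-A_i(x)\bigr).
	\]
	Every term after the first lies in $\pi\cdot(h_0,\dots,h_N)$. Hence
	\[
		\ord(F(y)-F(x))\ge\min\{q\ord h,\ \ord h+1\},
	\]
	and (3) and (4) follow by induction.
\end{proof}

For a subvariety $V$, let $\widehat V$ be the set of primitive vectors representing points of $V(\bar K_w)$. Note that $F(\widehat V)=\widehat{F(V)}$.

\begin{lem} \label{lem distance}
	Let $V\subseteq\PP^N_K$ have pure dimension $d<N$ and degree $\delta$. Let $y$ be a primitive vector and $t>0$. Suppose that $\ord f(y)\ge t$ for every form $f$ over $\OO$ vanishing on $V$. Then there is $x\in\widehat V$ with $\ord(x-y)\ge t/\delta$.
\end{lem}
\begin{proof}
	The homogeneous coordinate ring of $V$ over $\OO$ is flat. So the forms over $\bar\OO$ vanishing on $V$ are generated by those over $\OO$, and the hypothesis holds for them too.

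	Take $\ell_0,\dots,\ell_d$ as in Lemma \ref{lem noether}. Let $\Phi$ be the set of points $x$ of the affine cone over $V$ with $\ell_i(x)=\ell_i(y)$ for $0\le i\le d$. It is a finite subset of $\bar\OO^{N+1}$. Since the residue field is infinite, there is a linear form $\ell$ over $\bar\OO$ such that $\ord\ell(y-x)=\ord(y-x)$ for all $x\in\Phi$.

	The finite map $(\ell_0,\dots,\ell_d,\ell)$ sends the cone onto a hypersurface, whose reduced equation $P$ is a form of degree $\delta'\le\delta$. Since $\ell$ is integral over $\bar\OO[\ell_0,\dots,\ell_d]$, Gauss's lemma allows us to take $P$ over $\bar\OO$ and monic in the last variable. Then
	\[
		P(\ell_0(y),\dots,\ell_d(y),T)=\prod_{k=1}^{\delta'}\bigl(T-\ell(x^{(k)})\bigr)
	\]
	for some $x^{(k)}\in\Phi$. Setting $T=\ell(y)$ gives $\sum_k\ord(y-x^{(k)})\ge t$. One of the terms is at least $t/\delta>0$, and the corresponding $x^{(k)}$ is primitive.
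\end{proof}

\begin{prop} \label{prop tube}
	Suppose that $K$ is a number field. Let $V\subseteq\PP^N_K$ have pure dimension $d<N$ and degree at most $q^l$, where $l\in\Z_{\ge0}$. If $m\ge1$ and $a,b\ge l+m$, then every element of $\widehat{F^a(V)}$ is congruent to order $m$ to an element of $\widehat{F^b(V)}$.
\end{prop}
\begin{proof}
	Write the given element as $F^a(x)$ with $x\in\widehat V$, and put $j:=|a-b|$. Below, $f$ runs over the forms over $\OO$ vanishing on $V$.

	Suppose that $a\ge b$. Lemma \ref{lem expansion} (2) gives $\ord f(F^j(x))\ge1$. By Lemma \ref{lem distance}, there is $x'\in\widehat V$ with $\ord(F^j(x)-x')\ge q^{-l}$. Applying $F^b$ and using Lemma \ref{lem expansion} (3) and (4), we get $\ord(F^a(x)-F^b(x'))\ge m$.

	Suppose that $a<b$, and choose $z$ with $z^{q^j}=x$. Since $f(z)^{q^j}\equiv f(x)=0\pmod\pi$, we have $\ord f(z)\ge q^{-j}$. So there is $x'\in\widehat V$ with $\ord(z-x')\ge q^{-j-l}$. As $F^j(z)\equiv x\pmod\pi$, Lemma \ref{lem expansion} (3) gives $\ord(x-F^j(x'))\ge q^{-l}$. We conclude as before by applying $F^a$.
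\end{proof}

\section{A determinant inequality}
We now show that points of small height cannot be concentrated at $w$. Put $D_0:=(N+1)(q-1)$. For $D\ge1$, let $\mathcal B_D$ be the set of forms of degree $D$ of the shape
\[
	u_0(x)\,u_1(F(x))\cdots u_k(F^k(x)),\qquad k=\lfloor\log_qD\rfloor,
\]
where the $u_i$ are monomials of degree at most $D_0$. These forms have coefficients in $\OO$.

\begin{lem}[{cf.\ \cite{Baker06,Looper24}}] \label{lem spanning}
	The set $\mathcal B_D$ spans the forms of degree $D$ over $K$. For $b\in\mathcal B_D$, $v\in M$ and $x\in\bar K_v^{N+1}\setminus\{0\}$,
	\[
		\log|b(x)|_v\le DG_v(x)+D_0(1+\log_qD)C_v.
	\]
\end{lem}
\begin{proof}
	The complete intersection $K[x_0,\dots,x_N]/(F_0,\dots,F_N)$ vanishes in degrees above $D_0$. So $K[x_0,\dots,x_N]$ is generated over $K[F_0,\dots,F_N]$ by the monomials of degree at most $D_0$. Thus a form of degree $D$ is a sum of products $u(x)g(F(x))$, where $u$ is such a monomial and $g$ is a form of degree at most $D/q$. Repeating this for $g$ proves the first assertion. By \eqref{eq green},
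	\[
		\log|u_i(F^i(x))|_v\le(\deg u_i)(q^iG_v(x)+C_v).
	\]
	Since $\sum_iq^i\deg u_i=D$, the second assertion follows.
\end{proof}

\begin{defn}
	Fix $D\ge1$ and $t>0$. Let $I\subseteq\PP^N(\bar K_w)$ be a finite set, and represent its points by primitive vectors. We say that $I$ is \textit{$t$-thin} if there is a subspace $U\subseteq\bar K_w^{\,I}$ of dimension at most $|I|/2$ with the following property: for every form $g$ of degree $D$ over $\bar\OO$, the vector $(g(y))_{y\in I}$ is congruent to order $t$ to an element of $U$.
\end{defn}

This does not depend on the primitive representatives, since changing them multiplies each coordinate of $\bar K_w^{\,I}$ by a unit. Put $\kappa:=-\nu(\{w\})\log|\pi|_w>0$.

\begin{prop} \label{prop determinant}
	There is a constant $C>0$, depending only on the data of Setting \ref{setting}, with the following property. Let $\Sigma\subseteq\PP^N(\bar K)$ be a nonempty finite set imposing independent conditions on forms of degree $D\ge1$. If $K$ is not a number field, assume that its points are preperiodic. Suppose that, for every $K$-embedding $\tau:\bar K\to\bar K_w$, the set $\tau(\Sigma)$ has pairwise disjoint $t$-thin subsets which together contain at least half of its points. Then
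	\[
		\frac{\kappa t}{4}\le D\max_{x\in\Sigma}\hh(x)+C\log(D+1).
	\]
\end{prop}
\begin{proof}
	Represent the points by vectors $x^{(1)},\dots,x^{(r)}\in L^{N+1}$ satisfying \eqref{eq height}, with $L/K$ finite. By Lemma \ref{lem spanning}, there are $b_1,\dots,b_r\in\mathcal B_D$ such that $\Delta:=\det(b_i(x^{(j)}))\ne0$. For all $v$ and $\tau:L\to\bar K_v$, the same lemma gives
	\begin{equation} \label{eq away}
		\log|\tau\Delta|_v\le D\sum_jG_v(\tau x^{(j)})+rD_0(1+\log_qD)C_v+\epsilon_v\,r\log r,
	\end{equation}
	where $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise.

	Now let $v=w$, and let $y^{(j)}$ be a primitive multiple of $\tau x^{(j)}$. Let $I_1,\dots,I_k$ be the thin subsets, with subspaces $U_1,\dots,U_k$. In each row $(b_i(y^{(j)}))_j$, replace the part indexed by $I_a$ with a congruent element of $U_a$. The resulting matrix $B$ is integral, is congruent to $(b_i(y^{(j)}))$ to order $t$, and has rank at most
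	\[
		r-\tfrac12\textstyle\sum_a|I_a|\le 3r/4.
	\]
	Expand $\det(b_i(y^{(j)}))$ multilinearly in the rows of $B$ and of the difference of the two matrices. Each nonzero term uses at least $r/4$ rows of the difference. Hence the determinant has order at least $tr/4$, and
	\begin{equation} \label{eq at w}
		\log|\tau\Delta|_w\le D\sum_jG_w(\tau x^{(j)})+\frac{tr}{4}\log|\pi|_w .
	\end{equation}

	Average \eqref{eq away} for $v\neq w$, and \eqref{eq at w}, over $\tau$, and integrate over $M$. The left side becomes zero by the product formula for $N_{L/K}(\Delta)$. We finish by using \eqref{eq height} and $r\le(D+1)^N$, and dividing by $r$.
\end{proof}

\section{The essential minimum of a subvariety}
In this section and the next, $K$ is a number field, and $\kappa$ and $C$ are as in Proposition \ref{prop determinant}. They are effectively computable, and so are all the constants chosen below.

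\begin{thm} \label{thm bogomolov}
	For every $\epsilon>0$, there is $c>0$ such that $\mu(V)\ge c\,\delta^{-d-2-\epsilon}$ for every $K$-irreducible subvariety $V\subseteq\PP^N_K$ of dimension $d$ and degree $\delta$ that is not preperiodic.
\end{thm}
\begin{proof}
	We have $d<N$. The subvarieties $V_j:=F^j(V)$ are pairwise distinct and $K$-irreducible of dimension $d$, and $\deg V_j\le q^{jd}\delta$. Let $s,m_0\ge1$ be integers, which will be chosen independently of $V$. Put
	\[
		\eta:=\epsilon/N,\quad l:=\lceil\log_q\delta\rceil,\quad m:=\lceil\eta l\rceil+m_0,\quad n:=l+m,\quad J:=4s^{N+1},
	\]
	and
	\[
		Z:=V_n\cup\dots\cup V_{n+J-1},\quad E:=\deg Z,\quad D:=(2d+1)E,\quad r:=H_Z(D).
	\]

	\begin{cl}
		Any set of $r$ points of $Z(\bar K_w)$ is $sm$-thin.
	\end{cl}
	\begin{clproof}
		Let $Y$ have the smallest degree among $V_n,\dots,V_{n+J-1}$, so that $\deg Y\le E/J$. Let $\Lambda$ be the module of forms of degree $D$ over $\bar\OO$. Let $\Lambda'$ consist of those $g\in\Lambda$ whose divided derivatives $\partial^\alpha g/\alpha!$ vanish on $Y$ for all $|\alpha|<s$. The quotient $\Lambda/\Lambda'$ is finitely generated and torsionfree, so $\Lambda=\Lambda'\oplus\Lambda''$ with $\Lambda''$ free. There are at most $s^{N+1}$ multi-indices with $|\alpha|<s$. By Lemma \ref{lem hilbert} (1) and (2),
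		\[
			\operatorname{rank}\Lambda''\le s^{N+1}\,\frac EJ\binom{D+d}{d}\le\frac r2 .
		\]
		Let $g\in\Lambda'$ and $y\in\widehat Z$. By Proposition \ref{prop tube}, there is $x\in\widehat Y$ with $\ord(y-x)\ge m$. The divided derivatives of $g$ are integral, so
		\[
			g(y)=\sum_{|\alpha|\ge s}\frac{\partial^\alpha g}{\alpha!}(x)\,(y-x)^\alpha
		\]
		has order at least $sm$. We may therefore take for $U$ the span of the vectors of values of the elements of $\Lambda''$. This proves the claim.
	\end{clproof}

	Let $\theta>\mu(V)$. The points of height at most $q^{n+J}\theta$ are dense in $Z$, so $r$ of them impose independent conditions on forms of degree $D$. Their conjugates lie on $Z$, which is defined over $K$. By the claim and Proposition \ref{prop determinant},
	\begin{equation} \label{eq main}
		\frac{\kappa sm}{4}\le Dq^{n+J}\theta+C\log(D+1).
	\end{equation}

	We now choose $s$ and $m_0$. Since $E\le Jq^{(n+J)d}\delta$, there is $c_1>1$, depending only on $s$, $q$ and $N$, such that
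	\[
		D+1\le c_1\,\delta q^{nd}\le c_1q^{Nn}.
	\]
	Moreover, $n\le(1+1/\eta)m$. Choose first $s$ and then $m_0$ so that
	\[
		\frac{\kappa s}{16}\ge CN\Bigl(1+\frac1\eta\Bigr)\log q,\qquad \frac{\kappa sm_0}{16}\ge C\log c_1 .
	\]
	Then $C\log(D+1)\le\kappa sm/8$, and \eqref{eq main} yields
	\[
		\theta\ge\frac{\kappa}{8Dq^{n+J}}\ge\frac{\kappa}{8c_1q^J}\,\delta^{-1}q^{-n(d+1)}.
	\]
	Finally, $q^n\le q^{m_0+1}(q\delta)^{1+\eta}$ and $(d+1)\eta\le\epsilon$. The theorem follows.
\end{proof}

\begin{cor} \label{cor small points}
	Let $V\subseteq\PP^N_{\bar K}$ be a subvariety. There are $\theta>0$ and finitely many irreducible preperiodic subvarieties of $V$ whose union contains every point of $V$ of height less than $\theta$.
\end{cor}
\begin{proof}
	We use Noetherian induction, and may assume that $V$ is irreducible and not preperiodic. After a finite extension of $K$, Theorem \ref{thm bogomolov} gives $\mu(V)>0$. The points of height at most $\mu(V)/2$ then lie in a proper closed subset of $V$.
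\end{proof}

\begin{cor}
	Let $a\in\PP^N(\bar K)$, and let $\Sigma$ be any subset of $\bigcup_nF^{-n}(a)$. Every positive-dimensional irreducible component of the Zariski closure of $\Sigma$ is preperiodic.
\end{cor}
\begin{proof}
	For each $\theta>0$, all but finitely many points of $\Sigma$ have height less than $\theta$. Apply Corollary \ref{cor small points} to each component.
\end{proof}

Xie \cite{Xie18} treated the case of a single coherent backward orbit, which has one point at each level.

\section{Heights of points}
The factor $q^l\ge\delta$ in the previous section is needed only when $V$ is highly ramified at $w$. For points, high ramification produces thin sets of its own, and we can avoid this loss.

\begin{thm} \label{thm lehmer}
	For every $\epsilon>0$, there is $c>0$ such that $\hh(x)\ge c\,\delta^{-1-\epsilon}$ for every non-preperiodic $x\in\PP^N(\bar K)$ of degree $\delta$ over $K$.
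\end{thm}
\begin{proof}
	Put $\eta:=\epsilon/2$. Choose an integer $s\ge1$ with $\kappa s\eta\ge16C\log q$, and put $J:=2s^{N+1}$. We argue by induction on $\delta$. Theorem \ref{thm bogomolov} with $d=0$ covers all $\delta$ below any given bound. So we may assume that $\delta$ is large in terms of $F$, $K$ and $\epsilon$. Put
	\[
		n:=\lceil\eta\log_q\delta\rceil,\qquad Q:=q^n,\qquad\text{so that}\quad\delta^\eta\le Q\le q\delta^\eta .
	\]

	Let $V_j$ be the set of $K$-conjugates of $F^j(x)$. These sets are pairwise disjoint, since their heights $q^j\hh(x)$ are distinct. We regard them as subsets of $\PP^N(\bar K_w)$; these subsets do not depend on the embedding of $\bar K$. All fibers of $F^j:V_0\to V_j$ have the same cardinality. Let $k:=\delta/|V_n|$ be this cardinality for $j=n$.

	If $k^{1+\epsilon}\ge Q$, then $k>1$, and the induction hypothesis gives
	\[
		\hh(x)=Q^{-1}\hh(F^n(x))\ge Q^{-1}c\,(\delta/k)^{-1-\epsilon}\ge c\,\delta^{-1-\epsilon}.
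	\]
	We may therefore assume that
	\begin{equation} \label{eq small drop}
		Q/k\ge Q^{\epsilon/(1+\epsilon)}\ge\delta^{\eta\epsilon/(1+\epsilon)}.
	\end{equation}

	Let $K^{\mathrm{nr}}\subseteq\bar K_w$ be the maximal unramified extension of $K_w$, with valuation ring $\OO^{\mathrm{nr}}$. For $y\in V_0$, let $e(y):=[K^{\mathrm{nr}}(y):K^{\mathrm{nr}}]$, which is the size of the orbit of $y$ under the inertia group. Let $u$ be a uniformizer of $K^{\mathrm{nr}}(y)$. The valuation ring of this field is $\OO^{\mathrm{nr}}[u]$, so $y$ has a primitive representative
	\begin{equation} \label{eq uniformizer}
		y=P(u),\qquad P\in\OO^{\mathrm{nr}}[T]^{N+1},\qquad\ord u=1/e(y).
	\end{equation}

	\smallskip
	\noindent\textbf{Case 1: at least half of the points $y\in V_0$ have $e(y)\le Q$.}
	Let $\sigma\in\operatorname{Gal}(\bar K_w/K_w)$ induce the $q$-th power map on the residue field, and let $y$ be one of these points. By \eqref{eq uniformizer} and Lemma \ref{lem expansion} (3), $F^n(y)$ is congruent modulo $\pi$ to $a:=F^n(P(0))$, whose coordinates lie in $\OO^{\mathrm{nr}}$. For all $j\ge0$, we obtain
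	\[
		F^{n+j}(y)\equiv a^{q^j}\equiv\sigma^ja\equiv\sigma^jF^n(y)\pmod\pi .
	\]
	Apply $\sigma^{-j}F^n$. By Lemma \ref{lem expansion} (4),
	\begin{equation} \label{eq cluster}
		\ord\bigl(F^{2n+j}(\sigma^{-j}y)-F^{2n}(y)\bigr)\ge n .
	\end{equation}

	Let $Z:=V_{2n}\cup\dots\cup V_{2n+J-1}$ and $D:=|Z|\le J\delta$. The set $Z$ imposes independent conditions on forms of degree $D$. Call two points of $Z$ equivalent if they have primitive representatives that are congruent to order $n$.

	At least half of the points of $Z$ have the form $F^{2n+i}(y)$ with $0\le i<J$ and $e(y)\le Q$. By \eqref{eq cluster} for $\sigma^iy$, the class of such a point contains the $J$ distinct points $F^{2n+j}(\sigma^{i-j}y)$, where $0\le j<J$.

	Any class $I$ with $|I|\ge J$ is $sn$-thin. Indeed, represent its points as $z_0+h_z$ with $\ord h_z\ge n$. By Taylor expansion at $z_0$, we may take for $U$ the span of the vectors $(h_z^\alpha)_{z\in I}$ with $|\alpha|<s$, and there are at most $s^{N+1}=J/2$ of these. Proposition \ref{prop determinant} now gives
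	\[
		\frac{\kappa sn}{4}\le J\delta\,q^{2n+J}\hh(x)+C\log(J\delta+1).
	\]
	For $\delta>J$, the last term is at most $2C\log\delta\le\kappa sn/8$. Since $q^{2n}\le q^2\delta^\epsilon$, we conclude that $\hh(x)\ge\kappa\,(8Jq^{J+2})^{-1}\delta^{-1-\epsilon}$.

	\smallskip
	\noindent\textbf{Case 2: at least half of the points $y\in V_0$ have $e(y)>Q$.}
	Let $D:=|V_n|\le\delta$, and put
	\[
		t:=\bigl\lfloor(Q/4k)^{1/(N+2)}\bigr\rfloor .
	\]
	By \eqref{eq small drop} and since $\delta$ is large, we have $t\ge1$ and $C\log(\delta+1)\le\kappa t/8$.

	Let $y\in V_0$ with $e:=e(y)>Q$, and let $I\subseteq V_n$ be the inertia orbit of $F^n(y)$. Then $|I|\ge e/k$. Let $P^*$ be obtained from $P$ in \eqref{eq uniformizer} by raising all coefficients to the $Q$-th power. Each point $z\in I$ is represented by $F^n(P(u_z))$ for some conjugate $u_z$ of $u$ over $K^{\mathrm{nr}}$. By Lemma \ref{lem expansion} (1),
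	\[
		F^n(P(u_z))=P^*(u_z^Q)+h_z,\qquad\ord u_z^Q=Q/e,\qquad\ord h_z\ge1 .
	\]
	The value of an integral form at this vector is a polynomial in $u_z^Q$ and $h_z$, whose coefficients are integral and independent of $z$. A monomial $(u_z^Q)^bh_z^\alpha$ has order at least $t$ unless $b<te/Q$ and $|\alpha|<t$. Since $te/Q>1$, the number of these remaining monomials is at most
	\[
		\frac{2te}{Q}\cdot t^{N+1}\le\frac{e}{2k}\le\frac{|I|}{2}.
	\]
	Thus $I$ is $t$-thin.

	Distinct inertia orbits are disjoint, and those just considered contain at least half of $V_n$. Proposition \ref{prop determinant} gives
	\[
		\frac{\kappa t}{4}\le\delta Q\,\hh(x)+C\log(\delta+1).
	\]
	Hence $\hh(x)\ge\kappa\,(8q)^{-1}\delta^{-1-\eta}$.

	In both cases the constant is independent of $x$ and of $c$. The induction therefore closes once $c$ is small enough.
\end{proof}

\section{Preperiodic points over $\C_p$}
For maps defined over $\bar\Q$, Theorem \ref{main 2} follows from Corollary \ref{cor small points}. We now allow transcendental coefficients, as in \cite{Xie18}. Let $O$ be the valuation ring of $\C_p$.

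\begin{thm} \label{thm manin mumford}
	Let $F$ be given by forms $F_i\in O[x_0,\dots,x_N]$ of degree $q$ that reduce to $x_i^q$, where $q>1$ is a power of $p$. If the preperiodic points of $F$ are Zariski dense in an irreducible subvariety $V\subseteq\PP^N_{\C_p}$, then $V$ is preperiodic.
\end{thm}
\begin{proof}
	Suppose that $V$ is not preperiodic, so that $d:=\dim V<N$. Take $\ell_0,\dots,\ell_N$ as in Lemma \ref{lem noether}. For each $j>d$, there is a form $f_j\in O[\ell_0,\dots,\ell_d,\ell_j]$ that is monic in $\ell_j$ and vanishes on $V$. Let $E$ be the largest degree of the $f_j$.

	Let $A\subseteq O$ be the subring generated by the coefficients of the $F_i$ and the $f_j$, and by the entries of the matrix of $\ell_0,\dots,\ell_N$ and of its inverse. The maximal ideal of $O$ contracts to an ideal $\m$ of $A$, and $A/\m$ is a finite field. After replacing $F$ by an iterate, we have $a^q\equiv a\pmod\m$ for all $a\in A$. Let $K$ be the fraction field of $A$, and take the product formula and the place $w$ of Lemma \ref{lem moriwaki}. We are then in Setting \ref{setting}.

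	For $a\ne b$, the equation $F^a(x)=F^b(x)$ has finitely many solutions in $\PP^N$, because the two sides pull $\OO(1)$ back to different degrees on any curve. So every preperiodic point is defined over the algebraic closure $\bar K$ of $K$ in $\C_p$.

	Let $D$ be large, and put
	\[
		r:=\binom{D+d+1}{d+1},\qquad s:=\Bigl\lfloor\frac1E\Bigl(\frac{D}{2d+2}\Bigr)^{1/(N-d)}\Bigr\rfloor .
	\]
	The union $Z:=V\cup F(V)\cup\dots\cup F^D(V)$ has degree greater than $D$. By Lemma \ref{lem hilbert} (3), $H_Z(D)\ge r$. We can thus find a set $\Sigma$ of $r$ points imposing independent conditions on forms of degree $D$, each of the form $F^i(x)$ with $x\in V(\bar K)$ preperiodic.

	Fix a $K$-embedding $\tau:\bar K\to\bar K_w$. For such an $x$, we have $f_j(\tau x)=0$. By Lemma \ref{lem expansion} (2), each $f_j$ has order at least $1$ at every primitive representative of a point of $\tau(\Sigma)$.

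	Divide a form of degree $D$ over $\bar\OO$ by the monic polynomials $f_j^s$. The remainder is a combination of monomials in $\ell_0,\dots,\ell_N$ in which $\ell_j$ has exponent less than $sE$ for all $j>d$. The number of these monomials is at most
	\[
		(sE)^{N-d}\binom{D+d}{d}\le\frac{D}{2d+2}\binom{D+d}{d}\le\frac r2 .
	\]
	On $\tau(\Sigma)$, the form and its remainder are congruent to order $s$. Hence $\tau(\Sigma)$ is $s$-thin, and Proposition \ref{prop determinant} gives $\kappa s/4\le C\log(D+1)$. This fails for large $D$, since $s$ grows like a positive power of $D$.
\end{proof}

\end{document}
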